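\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\GC}{\Gamma_{\rm C}}
\newcommand{\GD}{\Gamma_{\rm D}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\tn}{{\rm t}}
\newcommand{\nr}{{\rm n}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wto}{\rightharpoonup}
\allowdisplaybreaks
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Dynamic Signorini contact with Coulomb friction\\[.3em]
for viscoelastic solids, with frictional heating and melting}

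\bigskip\bigskip

\noindent{\bf Summary}\\
Global weak solutions are constructed for a three-dimensional viscoelastic body
that hits and slides along a rigid obstacle. Non-penetration is imposed on the
displacement, friction obeys the local Coulomb law, and neither law is
regularised. The friction coefficient must stay below a threshold determined by
the geometry and the viscosity tensor. The loads, the initial data and the time
interval are unrestricted. The main case is the Kelvin--Voigt solid. The result
also covers a Jeffreys solid heated by friction, with a relaxed Stefan transition.
Strong convergence of penalised solutions is obtained by comparing their energy
balance with that of their weak limit. The comparison is made possible by a
potential estimate for the accumulated contact impulse. The solutions conserve
energy.

\smallskip
\noindent{\bf Keywords:} unilateral contact, Coulomb friction, Kelvin--Voigt and
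Jeffreys rheologies, frictional heat, Stefan problem, energy conservation, weak
solutions.

\smallskip
\noindent AMS Classification: 35Q74, 35R35, 74H20, 74M10, 74M15, 80A22.

\section{Introduction}

{\it Unilateral contact with dry friction} is among the oldest models in
mechanics. Its formulation for deformable bodies, which combines Signorini's
condition with Coulomb's law, goes back to Duvaut and Lions \cite{DL}. It is used
for brakes and machine tools, for glaciers sliding over their beds, and for
tectonic faults. In these situations friction also produces heat, sometimes
enough to melt the material.

The mathematical difficulty is that the frictional power is the product of the
contact pressure and the slip speed. The energy estimate gives only weak
convergence of each factor. Ne\v cas, Jaru\v sek and Haslinger \cite{NJH} overcame
this in {\it statics}, for a small friction coefficient, by proving additional
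regularity along the boundary. Their method was extended to {\it quasistatic}
evolution by Andersson \cite{And} and by Rocca and Cocu \cite{RC}. For the planar
static problem, Ballard and Iurlano \cite{BI} treat large coefficients as well.

In {\it dynamics}, the existence theorems known to us change one of the two laws,
even when the body is viscous. Penetration is allowed in the normal-compliance
models \cite{MO}. The friction bound is prescribed in \cite{Jar}, and it is computed
from a mollified pressure in \cite{Coc,KS}. The closest result is that of
Jaru\v sek and Eck \cite{JE}. It keeps the local Coulomb law, with a small
coefficient, but imposes the unilateral condition on the {\it velocity}. A point
that has left the obstacle can then never move towards it again, so impacts are
not described. To our knowledge, existence with both original laws has remained
open, even for the Kelvin--Voigt solid and an arbitrarily small positive
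coefficient. See the monographs \cite{EJK,SST} for the background.

We solve this problem for coefficients below a threshold. One step of the proof parallels
Roub\'\i\v cek's analysis of the thermomechanical Stefan problem \cite{Rou}.
There a fixed Stokes dashpot acts in parallel with all the temperature-dependent
elements. The limit is shown to satisfy the mechanical energy balance, and
comparison with the approximate balance then makes the rates converge strongly,
as the $L^1$-theory of the heat equation requires \cite[Sect.\,6, Step 4]{Rou}.
We make this comparison {\it before} the limit is known to be a solution, and use
it to identify the friction law. No additional spatial regularity of the solution
is needed. The comparison does require that the limit pressure acts only where
the gap is closed. To prove this, we integrate the dashpot in time and use that
the accumulated normal impulse is an increasing family of positive measures.

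Section~\ref{s2} presents the classical Kelvin--Voigt problem and its energetics.
Section~\ref{s3} adds creep, frictional heating and melting, following \cite{Rou}.
Three analytical tools are prepared in Section~\ref{s4}. The existence theorem,
which covers both models, is stated and proved in Section~\ref{s5}. Its scope is
discussed in Section~\ref{s6}.

\section{A preliminary model: a Kelvin--Voigt body and a rigid obstacle}\label{s2}

The body occupies a bounded domain $\Omega\subset\R^3$ with boundary $\Gamma$ and
outer normal $n$. It is clamped on $\GD\subset\Gamma$, which may be empty, and it
can touch the obstacle on $\GC\subset\Gamma$. We write $z_\nr=z\cdot n$,
$z_\tn=z-z_\nr n$ and $e(z)=\frac12(\nabla z+\nabla z^\top)$. The variables and
data are the following:

\begin{center}
\fbox{\begin{tabular}{ll@{\qquad}ll}
$u$, $v$ & displacement, velocity & $\varrho$ & mass density\\
$\sigma$, $S$ & total and elastic stress & $\bbC$, $\bbD$ & elasticity and viscosity tensors\\
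$p$ & contact pressure & $h$, $\mu$ & gap, friction coefficient\\
$\tau$ & friction traction & $f$ & external load
\end{tabular}}
\end{center}

\noindent In $(0,\infty)\times\Omega$ we consider
\begin{subequations}\label{KV}
\begin{align}
&\varrho\,\partial_tv=\dv\sigma+f,\qquad v=\partial_tu,\qquad
\sigma=\bbD e(v)+S,\label{mom}\\
&S=\bbC e(u),\label{hooke}
\end{align}
\end{subequations}
with $u(0)=u_0$ and $v(0)=v_0$. We prescribe $u=0$ on $\GD$ and $\sigma n=0$ on
$\Gamma\setminus(\GD\cup\GC)$. On $\GC$ we write $\sigma n=\tau-pn$ with
$\tau\cdot n=0$ and require
\begin{subequations}\label{contact}
\begin{align}
&u_\nr\le h,\qquad p\ge0,\qquad p\,(u_\nr-h)=0&&\text{(Signorini)},\\
&|\tau|\le\mu p,\qquad \tau\cdot v_\tn=-\mu p|v_\tn|&&\text{(Coulomb)}.
\end{align}
\end{subequations}
Testing \eqref{mom} by $v$ gives, formally,
\begin{equation}\label{en0}
\frac{\rm d}{{\rm d}t}\underbrace{\int_\Omega\frac\varrho2|v|^2
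+\frac12\bbC^{-1}S:S\dd x}_{=:\,E}
+\underbrace{\int_\Omega\bbD e(v):e(v)\dd x+\int_{\GC}\mu p|v_\tn|\dd a}
_{\text{dissipation rate}}
=\langle f,v\rangle-\int_{\GC}p\,v_\nr\dd a .
\end{equation}
The last integral vanishes for smooth solutions, because $u_\nr$ is maximal in
time wherever $p>0$.

\begin{remark}[{\sl Two ways to lose compactness}]\label{two}
Approximate pressures might concentrate on many tiny spots. The slip velocity on
these spots need not be close to its weak limit, which would spoil Coulomb's law.
The spots might also be the tips of small asperities raised by friction. The limit
would then show a pressure across an open gap, and the last term in \eqref{en0}
could absorb energy. The energy comparison excludes the first phenomenon only
after the second has been excluded. This fixes the order of the proof.
\end{remark}

\section{A thermomechanical model with creep and melting}\label{s3}

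We now take the Jeffreys rheology and the relaxed Stefan problem of \cite{Rou},
here at small strains; for phase relaxation see also \cite{Vis}. The new unknowns
are the inelastic strain $\Pi$, the temperature $\theta$ measured from the melting
point, the liquid fraction $\chi$, and the enthalpy $w=c\theta+\ell\chi$. We keep
\eqref{mom} and \eqref{contact}, and replace \eqref{hooke} by
\begin{subequations}\label{TM}
\begin{align}
&S=\bbC(e(u)-\Pi),\qquad \partial_t\Pi=g(w)\dev S,\label{creep}\\
&\partial_tw-\kappa\Delta\theta=\xi:=\bbD e(v):e(v)+g(w)|\dev S|^2,\label{heat}\\
&\omega\,\partial_t\chi+N_{[0,1]}(\chi)\ni\Upsilon(\theta).\label{phase}
\end{align}
\end{subequations}
Here $c$ is the heat capacity, $\ell$ the latent heat, $\kappa$ the conductivity,
$\omega$ a relaxation time, and $N_{[0,1]}$ the normal cone to $[0,1]$. The
fluidity $g$ is the reciprocal of the Maxwell viscosity. The frictional heat
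enters through the boundary:
\begin{equation}\label{flux}
\kappa\nabla\theta\cdot n=\mu p|v_\tn|\ \text{ on }\GC,\qquad
\kappa\nabla\theta\cdot n=0\ \text{ on }\Gamma\setminus\GC .
\end{equation}
We prescribe $\Pi(0)=0$, $\theta(0)=\theta_0$, $\chi(0)=\chi_0$, and put
$w_0=c\theta_0+\ell\chi_0$. The mechanical and the total energy balances read
\begin{subequations}\label{en}
\begin{align}
&E(t)+\int_0^t\!\!\int_\Omega\xi\dd x\dd s+\int_{[0,t]\times\GC}\mu|v_\tn|\dd p
=E(0)+\int_0^t\langle f,v\rangle\dd s,\label{en1}\\
&E(t)+\int_\Omega w(t)\dd x=E(0)+\int_\Omega w_0\dd x
+\int_0^t\langle f,v\rangle\dd s,\label{en2}
\end{align}
\end{subequations}
where $p$ is now understood as a measure in time and space. For $g=0$, the
mechanical part decouples and is exactly the problem of Section~\ref{s2}.

\section{Function spaces and a potential estimate}\label{s4}

We assume throughout that
\begin{subequations}\label{geo}
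\begin{align}
&\Omega\text{ is a bounded Lipschitz domain, and }\GC,\GD\subset\Gamma
\text{ are compact},\\
&\text{there is an open }U\supset\GC\text{ with }U\cap\GD=\emptyset
\text{ and }\Gamma\cap U\text{ of class }C^{1,1},\\
&\bbD\text{ is Lipschitz on }\overline\Omega,\text{ fully symmetric and uniformly
positive definite}.
\end{align}
\end{subequations}
Positive definiteness refers to symmetric matrices. The letters $C,C_1,C_2$
denote constants depending only on the objects in \eqref{geo}. We extend $n$ from
$\GC$ to a Lipschitz field with $|n|\le1$ and compact support in $U$. Then $z_\nr$
and $z_\tn$ are defined in all of $\Omega$.

Let $V=\{z\in H^1(\Omega;\R^3);\ z=0\text{ on }\GD\}$, and define
\[
\langle Az,y\rangle=\int_\Omega\bbD e(z):e(y)+z\cdot y\dd x,\qquad
\|z\|^2=\langle Az,z\rangle,\qquad \langle BS,y\rangle=\int_\Omega S:e(y)\dd x .
\]
By Korn's inequality, $\|\cdot\|$ is equivalent to the $H^1$-norm, and
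$A:V\to V^*$ is an isometry. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$.

As in \cite{JE,EJK}, velocities will have half a derivative in time. With the
unitary Fourier transform in $t$, put
\[
[\varphi]^2=\int_\R|s|\,\|\widehat\varphi(s)\|_2^2\dd s
=\frac1{2\pi}\int_\R\!\int_\R\frac{\|\varphi(t)-\varphi(t')\|_2^2}{|t-t'|^2}
\dd t\dd t',\qquad
\|\varphi\|_X^2=\|\varphi\|_{L^2(\R;H^1(\Omega))}^2+[\varphi]^2 .
\]
This defines a Hilbert space $X$ of scalar or vector functions, in which smooth
functions on $\R\times\overline\Omega$ are dense. Bounded Lipschitz functions are
multipliers of $X$. The subspace $X_{\rm c}$ consists of the functions with compact
support in time. We write $\varphi\in X_\loc$ if $\zeta\varphi\in X$ for all
$\zeta\in C_{\rm c}^\infty(\R)$, and understand convergence in $X_\loc$ in the same
way. The form $\langle\!\langle\partial_t\varphi,\psi\rangle\!\rangle
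=\int_\R\int_\Omega\partial_t\varphi\cdot\psi$ extends to $X\times X$ and to
$X_\loc\times X_{\rm c}$. By density,
\begin{equation}\label{skew}
|\langle\!\langle\partial_t\varphi,\psi\rangle\!\rangle|\le[\varphi][\psi],\qquad
\langle\!\langle\partial_t\varphi,\zeta\varphi\rangle\!\rangle
=-\frac12\int_\R\zeta'\|\varphi\|_2^2\dd t .
\end{equation}

The first tool is a known interpolation inequality. It involves no boundary
condition, although $H^{-1}(\Omega)=H_0^1(\Omega)^*$.

\begin{lemma}\label{L1}
$[\varphi]^2\le C\,\|\varphi\|_{L^2(\R;H^1(\Omega))}
\|\partial_t\varphi\|_{L^2(\R;H^{-1}(\Omega))}$.
\end{lemma}

\begin{proof}
Let $0\ne z\in H^1(\Omega)$, $0<\varepsilon\le1$ and
$d_\varepsilon=\min(1,{\rm dist}(\cdot,\Gamma)/\varepsilon)$. The integral of
$|z|^2$ over $\{d_\varepsilon<1\}$ is at most
$C\varepsilon\||z|^2\|_{W^{1,1}}$. Since $d_\varepsilon z\in H_0^1(\Omega)$, we get
\[
\|z\|_2^2\le\|z\|_{H^{-1}}\big(\|z\|_{H^1}+\varepsilon^{-1}\|z\|_2\big)
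+C\varepsilon\|z\|_2\|z\|_{H^1}
\]
with some $C\ge1$. The choice $\varepsilon=\|z\|_2/(2C\|z\|_{H^1})$ gives
$\|z\|_2^2\le(2+4C)\|z\|_{H^1}\|z\|_{H^{-1}}$. Apply this to
$z=\widehat\varphi(s)$, multiply by $|s|$ and integrate.
\end{proof}

The second tool is a splitting of Brezis--Lieb type. The modulus is not Lipschitz
continuous on $X$, but it does not increase the defect of strong convergence.

\begin{lemma}\label{L2}
Let $z_k\wto z$ in $X$ and $z_k\to z$ in $L^2(\R\times\Omega)$. Then
$\psi_k=|z_k|-|z|\wto0$ in $X$, and
\[
[\psi_k]\le[z_k-z]+o(1),\qquad
\|\nabla\psi_k\|_{L^2(\R\times\Omega)}\le\|\nabla(z_k-z)\|_{L^2(\R\times\Omega)}+o(1).
\]
In particular, $z\mapsto|z|$ is continuous on $X$.
\end{lemma}

\begin{proof}
Arguing along subsequences, we may assume $z_k\to z$ a.e. Let
${\rm sgn}\,y=y/|y|$ and ${\rm sgn}\,0=0$. Then
\[
\nabla\psi_k=(\nabla(z_k-z))^\top{\rm sgn}\,z_k
+(\nabla z)^\top({\rm sgn}\,z_k-{\rm sgn}\,z).
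\]
The last term tends to zero in $L^2$ by dominated convergence, because
$\nabla z=0$ a.e.\ on $\{z=0\}$. Next, put $d=z(t)-z(t')$ and
$c_k=|z_k(t')+d|-|z_k(t')|$. We have
\[
\big||z_k(t)|-|z_k(t')|-c_k\big|\le|(z_k-z)(t)-(z_k-z)(t')| .
\]
The quantity $c_k-|z(t)|+|z(t')|$ is bounded by $2|d|$ and tends to zero a.e.
Dominated convergence in the double integral defining $[\,\cdot\,]$ gives the
first inequality. Finally, $\psi_k$ is bounded in $X$ and tends to zero in $L^2$.
\end{proof}

We say that a Radon measure $p\ge0$ on $[0,\infty)\times\GC$ has {\it finite
energy} if for every $T$ there is $K_T$ such that
$\int|\varphi|\dd p\le K_T\|\varphi\|_X$ for all Lipschitz $\varphi$ vanishing for
$|t|\ge T$. The restriction to the boundary then extends to a continuous linear
map $X_\loc\to L^1_\loc(p)$. By Lemma~\ref{L2}, this map commutes with the modulus
and with the positive part. All statements holding ``$p$-a.e.''\ refer to this
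trace. Points have zero capacity in $H^{1/2}(\R)$, so $p$ gives no mass to a
single time. Hence the trace depends only on the values of the function for $t>0$.

The third tool is a pointwise bound for the viscous response to a boundary
impulse. For $0<r\le1$ let $G_r(x)=e^{-|x|/r}/(4\pi|x|)$, the fundamental solution
of $r^{-2}-\Delta$. For $\nu\in H^{-1}(\R^3)$ put
\[
|\nu|_r^2=\int_{\R^3}\frac{|\widehat\nu(y)|^2}{r^{-2}+|y|^2}\dd y .
\]
If $\nu,\nu'$ are positive measures in $H^{-1}(\R^3)$, the associated scalar
product equals $\int G_r*\nu\dd\nu'$, cf.\ \cite{AH}. Moreover,
\begin{equation}\label{rnorm}
|\nu|_r\le\|\nu\|_{H^{-1}(\R^3)},\qquad\lim_{r\to0}|\nu|_r=0 .
\end{equation}

We use the classical $H^2$-estimate up to a traction-free $C^{1,1}$ boundary for
coercive systems with Lipschitz coefficients \cite[Thm.\,4.18]{McL}. After scaling
and the embedding $H^2\subset C^{1/2}$, it takes the following form. Write
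$\Omega_R(x)=\Omega\cap B_R(x)$. There is $R_0\in(0,1]$ such that, if $x\in\GC$,
$R\le R_0$, $b\in L^2(\Omega;\R^3)$ and $z=A^{-1}b$, then
\begin{equation}\label{reg}
\sup_{\Omega_{R/2}(x)}|z|+R^{1/2}|z|_{C^{1/2}(\Omega_{R/2}(x))}
\le C\big(R^{-3/2}\|z\|_{L^2(\Omega_R(x))}+R^{1/2}\|b\|_{L^2(\Omega_R(x))}\big).
\end{equation}

\begin{lemma}\label{L3}
Let $J\in V^*$ act as a finite vector measure on $\GC$ on those functions of $V$
that are continuous up to the boundary near $\GC$. Let $|J|$ be the variation of
this measure and
$|J|_*=\sup\{\int\varphi\cdot{\rm d}J;\ \|\varphi\|_{C^{1/2}(\GC)}\le1\}$.
For each $r\le R_0$ there is $K_r$, independent of $J$, such that
\[
|(A^{-1}J)(x)|\le C\,(G_r*|J|)(x)+K_r|J|_*\qquad\text{for a.a.\ }x\in\GC .
\]
\end{lemma}

\begin{proof}
We use the standard duality argument for Green's matrices, cf.\ \cite{HK}. Fix
$x\in\GC$, a unit vector $\mathsf e$ and $\varepsilon\le r/8$. Let $N=A^{-1}b$ with
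$b=\mathsf e\,1_{\Omega_\varepsilon(x)}/|\Omega_\varepsilon(x)|$. Then
$\|N\|_6\le C\|b\|_{6/5}\le C\varepsilon^{-1/2}$ and
$\|b\|_2\le C\varepsilon^{-3/2}$. So \eqref{reg} with $R=\varepsilon$ gives
$|N|\le C/\varepsilon$ on $\GC$.

Now let $y\in\GC$ and $R=\min(|x-y|/2,R_0)$, and suppose $R\ge2\varepsilon$. If
$b'\in L^2$ is supported in $\Omega_R(y)$, the symmetry of $A$ and \eqref{reg} at
$x$ give
\[
\Big|\int_\Omega N\cdot b'\dd x\Big|\le\sup_{\Omega_\varepsilon(x)}|A^{-1}b'|
\le CR^{-1/2}\|A^{-1}b'\|_6\le CR^{-1/2}\|b'\|_{6/5}\le CR^{1/2}\|b'\|_2 .
\]
Thus $\|N\|_{L^2(\Omega_R(y))}\le CR^{1/2}$. By \eqref{reg} at $y$, we obtain
$|N(y)|\le C/R$ and $|N|_{C^{1/2}(\Omega_{R/2}(y))}\le CR^{-3/2}$. Together with
the first bound, this shows $|N(y)|\le C/|x-y|$ for all $y\in\GC$.

Take a Lipschitz cut-off $\psi$ that equals $1$ on $B_{r/2}(x)$ and vanishes
outside $B_r(x)$. Then $|\psi N|\le CG_r(x-\cdot)$ on $\GC$, and $(1-\psi)N$ is
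bounded in $C^{1/2}(\GC)$ independently of $x$ and $\varepsilon$. The mean of
$\mathsf e\cdot A^{-1}J$ over $\Omega_\varepsilon(x)$ equals
\[
\langle J,N\rangle=\int\psi N\cdot{\rm d}J+\int(1-\psi)N\cdot{\rm d}J .
\]
As $\varepsilon\to0$, these means converge to the trace for a.a.\ $x$.
\end{proof}

\section{Analysis by penalisation}\label{s5}

Besides \eqref{geo}, we assume
\begin{subequations}\label{ass}
\begin{align}
&\bbC\text{ is bounded, measurable, fully symmetric and uniformly positive definite},\\
&\varrho,c,\kappa,\omega>0,\quad\ell\ge0,\quad
g,\Upsilon:\R\to\R\text{ are bounded and continuous},\quad g\ge0,\\
&\mu\ge0\text{ is Lipschitz on }\overline\Omega,\quad h\in H^1(\Omega),\quad
f\in L^2_\loc([0,\infty);V^*),\\
&u_0\in V,\quad (u_0)_\nr\le h\text{ on }\GC,\quad v_0\in L^2(\Omega;\R^3),\quad
\theta_0\in L^1(\Omega),\quad\chi_0\in L^\infty(\Omega;[0,1]).
\end{align}
\end{subequations}

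\begin{definition}[Weak solutions]\label{def}
A weak solution to \eqref{mom}, \eqref{contact}, \eqref{TM}, \eqref{flux}, with the
initial and boundary conditions above, is a tuple $(u,\Pi,\theta,\chi,p,\tau)$
with the following properties for every $T>0$:
\begin{itemize}
\item $u\in H^1(0,T;V)$, $u(0)=u_0$, and $v=\partial_tu$ is weakly continuous in
$L^2(\Omega;\R^3)$ and is the restriction of a function from $X_\loc$;
\item $\Pi\in H^1(0,T;L^2(\Omega;\R^{3\times3}))$ and
$\chi\in W^{1,\infty}(0,T;L^\infty(\Omega))$ attain their initial values and
satisfy \eqref{creep} and \eqref{phase} a.e.;
\item $\theta\in L^\infty(0,T;L^1(\Omega))\cap L^q(0,T;W^{1,q}(\Omega))$ for
$1\le q<5/4$;
\item $p$ is a measure of finite energy and $\tau$ is a vector Radon measure on
$[0,\infty)\times\GC$.
\end{itemize}
Moreover, for all $z\in C_{\rm c}^\infty(\R;V)$ and
$\varphi\in C_{\rm c}^\infty(\R\times\overline\Omega)$,
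\begin{subequations}\label{weak}
\begin{align}
&\int_0^\infty\!\!\!\int_\Omega\sigma:e(z)-\varrho v\cdot\partial_tz\dd x\dd t
=\int_\Omega\varrho v_0\cdot z(0)\dd x+\int_0^\infty\!\langle f,z\rangle\dd t
+\int z\cdot{\rm d}\tau-\int z_\nr\dd p,\label{w1}\\
&\int_0^\infty\!\!\!\int_\Omega\kappa\nabla\theta\cdot\nabla\varphi
-w\,\partial_t\varphi-\xi\varphi\dd x\dd t
=\int_\Omega w_0\varphi(0)\dd x+\int\varphi\,\mu|v_\tn|\dd p,\label{w2}
\end{align}
and the contact laws hold in the form
\begin{align}
&u_\nr(t)\le h\ \text{ a.e.\ on }\GC\text{ for all }t\ge0,\qquad
u_\nr=h\quad p\text{-a.e.},\label{w3}\\
&\tau\cdot n=0,\qquad|\tau|\le\mu p,\qquad v_\tn\cdot\tau=-\mu|v_\tn|\,p
\qquad\text{as measures}.\label{w4}
\end{align}
\end{subequations}
\end{definition}

\begin{theorem}\label{main}
Let \eqref{geo} hold. There is $\mu_*>0$, depending only on $\Omega$, $\GC$, $\GD$
and $\bbD$, such that a weak solution in the sense of Definition~\ref{def} exists
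whenever \eqref{ass} holds and $\max\mu\le\mu_*$. This solution satisfies
$v_\nr=0$ $p$-a.e., and it satisfies both balances \eqref{en} for a.a.\ $t>0$.
In particular, taking $g=0$, the Kelvin--Voigt problem
\eqref{KV}--\eqref{contact} has a global weak solution.
\end{theorem}

\noindent{\it Proof.} The argument has six steps. We write $m=\max\mu$ and assume
$m\le1$. The letter $K$ denotes constants that may depend on all the data and on
a time horizon $T$, but not on the approximation index $k$. Double integrals
$\iint$ are taken over $(0,\infty)\times\GC$.

\medskip\noindent{\it Step 1: Approximation.}
For $k\in\mathbb N$ we replace the contact laws by
\begin{equation}\label{pen}
p^k=k\,(u^k_\nr-h)^+,\qquad
\tau^k=-\mu p^k\frac{v^k_\tn}{\max(|v^k_\tn|,1/k)} .
\end{equation}
The frictional heat $q^k=-\tau^k\cdot v^k$ is nonnegative, and
\begin{equation}\label{q}
\mu p^k(|v^k_\tn|-1/k)\le q^k\le\mu p^k|v^k_\tn| .
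\end{equation}
The momentum equation becomes
\begin{equation}\label{momk}
\varrho\,\partial_tv^k+B(\bbD e(v^k)+S^k)=f+\tau^k-p^kn\qquad\text{in }V^*,
\end{equation}
where the last two terms act by integration over $\GC$. In \eqref{TM} we replace
$g(w)$ and $\Upsilon(\theta)$ by the retarded coefficients
\[
g^k(t)=g(w^k(t-1/k)),\qquad\Upsilon^k(t)=\Upsilon(\theta^k(t-1/k)),
\]
with $(\theta^k,w^k)=(\theta_0,w_0)$ for $t\le0$. In \eqref{flux} we use the flux
$q^k$.

This system is solved successively on intervals of length $1/k$, on each of which
$g^k$ and $\Upsilon^k$ are known. For given square-integrable $p^k\ge0$ and $S^k$,
equation \eqref{momk} is a parabolic equation with a monotone, continuous boundary
term. It has a unique solution $v^k\in L^2(V)\cap H^1(V^*)$, which depends
Lipschitz continuously and causally on $(p^k,S^k)$. Conversely, \eqref{pen} and
\eqref{creep} determine $(p^k,S^k)$ from $v^k$. At time $t$, the $L^2$-distance of
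two such pairs is bounded by a multiple of $\int^t\|v_1-v_2\|\dd s$. Hence a power
of the composed map is a contraction, and the mechanical part is solved.

The inclusion for $\chi^k$ is solved pointwise in $x$, and
$|\partial_t\chi^k|\le\sup|\Upsilon|/\omega$. It remains to solve the linear heat
equation $c\,\partial_t\theta^k-\kappa\Delta\theta^k=\xi^k-\ell\partial_t\chi^k$
with the flux $q^k$. By the $L^1$-theory \cite{BG}, \cite[Sect.\,8.2]{KR}, this
problem has a solution in $C([0,T];L^1)\cap L^q(0,T;W^{1,q})$ for $q<5/4$. Its
norm is controlled by the $L^1$-norms of the source, the flux and the initial
value.

\medskip\noindent{\it Step 2: A-priori estimates and weak limits.}
Testing \eqref{momk} by $v^k$ gives
\[
\frac{\rm d}{{\rm d}t}\Big(E^k+\frac k2\int_{\GC}|(u^k_\nr-h)^+|^2\dd a\Big)
+\int_\Omega\xi^k\dd x+\int_{\GC}q^k\dd a=\langle f,v^k\rangle .
\]
The penalty energy vanishes at $t=0$. By Gronwall's inequality, on every interval
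$(0,T)$ the velocities are bounded in $L^\infty(L^2)\cap L^2(V)$, the stresses
$S^k$ in $L^\infty(L^2)$, the heat sources $\xi^k$ and $q^k$ in $L^1$, and the
penalty energy in $L^\infty$. Testing \eqref{momk} by the field $n$, to which
$\tau^k$ is orthogonal, gives
\begin{equation}\label{mass}
\int_0^T\!\!\int_{\GC}p^k\dd a\dd t\le K .
\end{equation}

We extend all $v^k$ to $t<0$ by the same function
$\bar v(t)=\zeta_0(t)e^{tA}v_0$. Here $\zeta_0$ is smooth, $\zeta_0(0)=1$ and
$\zeta_0=0$ for $t\le-1$, so that $\bar v\in L^2(V)\cap H^1(V^*)$. We put
$u^k(t)=u_0+\int_0^tv^k$ for all $t\in\R$, and
\[
F^k=B(\bbD e(v^k)+S^k)-f\ \text{ for }t>0,\qquad
F^k=-\varrho\,\partial_t\bar v\ \text{ for }t<0 .
\]
Then $F^k$ is bounded in $L^2_\loc(\R;V^*)$, and $\varrho\,\partial_tv^k=-F^k$ in
$H^{-1}(\Omega)$. By Lemma~\ref{L1}, $v^k$ is bounded in $X_\loc$. By mollification
in time, \eqref{momk} extends to
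\begin{equation}\label{Xk}
\varrho\langle\!\langle\partial_tv^k,z\rangle\!\rangle
+\int_\R\langle F^k,z\rangle\dd t=\iint(\tau^k-p^kn)\cdot z
\qquad\text{for all $V$-valued }z\in X_{\rm c}.
\end{equation}
Choosing $z=|\varphi|n$, we find
\begin{equation}\label{pX}
\iint(p^k+|\tau^k|)|\varphi|\le K\|\varphi\|_X
\qquad\text{if $\varphi\in X$ vanishes for }|t|\ge T .
\end{equation}

We pass to a diagonal subsequence and write $\delta u=u^k-u$, $\delta v=v^k-v$,
and so on. We have $v^k\wto v$ in $X_\loc$ and, by the Aubin--Lions theorem,
$v^k\to v$ in $L^2((0,T)\times\Omega)$. By the Arzel\`a--Ascoli theorem,
\begin{equation}\label{unif}
\delta u(t_k)\wto0\text{ in }V,\qquad
\delta v(t_k)\wto0\ \text{ and }\ \int_0^{t_k}\delta S\dd s\wto0\ \text{ in }L^2(\Omega)
\end{equation}
for every bounded sequence $t_k\ge0$. The bound on the penalty energy gives the
inequality in \eqref{w3}.

By \eqref{mass}, $p^k\wto p$ and $\tau^k\wto\tau$ as measures, with
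$\tau\cdot n=0$ and $|\tau|\le\mu p$. By \eqref{pX}, the measure $p$ has finite
energy, and by density
\begin{equation}\label{pconv}
\iint p^k\varphi\to\int\varphi\dd p,\qquad
\iint\tau^k\cdot z\to\int z\cdot{\rm d}\tau\qquad\text{for all }\varphi,z\in X_{\rm c}.
\end{equation}
The limit of \eqref{Xk} is therefore
\begin{equation}\label{Xlim}
\varrho\langle\!\langle\partial_tv,z\rangle\!\rangle+\int_\R\langle F,z\rangle\dd t
=\int z\cdot{\rm d}\tau-\int z_\nr\dd p
\qquad\text{for all $V$-valued }z\in X_{\rm c},
\end{equation}
which contains \eqref{w1}.

The temperatures are bounded in $L^q(W^{1,q})$, and their time derivatives are
bounded in $L^1((W^{1,q'})^*)$ for $1<q<5/4$. Hence we may assume
$\theta^k\to\theta$ in $L^1((0,T)\times\Omega)$. Then
$\Upsilon^k\to\Upsilon(\theta)$ in $L^1$. The solution of \eqref{phase} depends
continuously on its right-hand side, so $\chi^k\to\chi$ in $C([0,T];L^1)$ and
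\eqref{phase} holds. Consequently we may assume $g^k\to g(w)$ a.e., and
\eqref{creep} holds as well. Now
\[
\partial_t\delta\Pi=g^k\dev\delta S+(g^k-g(w))\dev S,
\]
and the last term tends to zero in $L^2$. Gronwall's inequality yields
\begin{equation}\label{dS}
\int_0^t\|\delta S\|_2^2\dd s\le KI_k(t)+o(1),\qquad\text{where}\quad
I_k(t):=\int_0^t\|\delta u\|^2\dd s,
\end{equation}
uniformly in $t\le T$.

\medskip\noindent{\it Step 3: Strong convergence of the displacements.}
We introduce the impulses
\[
P^k(t)=\int_0^tp^k\dd s,\qquad Q^k(t)=\int_0^t\tau^k\dd s,\qquad J^k=Q^k-P^kn .
\]
Since $\bbD$ does not depend on time, integration of \eqref{momk} gives
\[
J^k(t)=(A-{\rm Id})(u^k(t)-u_0)+\varrho(v^k(t)-v_0)+\int_0^t(BS^k-f)\dd s .
\]
By \eqref{unif}, $J^k(t)\wto J(t)$ in $V^*$ for some $J(t)$, and
$\delta J(t_k)\wto0$ for bounded $t_k$. Because
$\langle P^k,\varphi\rangle=-\langle J^k,\varphi n\rangle$ and
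$\langle Q^k,z\rangle=\langle J^k,z_\tn\rangle$, the other two impulses also
converge weakly, and
\begin{equation}\label{PQ}
\|\delta P(t)\|_{H^{-1}(\R^3)}+\|\delta Q(t)\|_{V^*}\le C\|\delta J(t)\|_{V^*}.
\end{equation}
By \eqref{mass}, all three converge as measures too. Thus $\delta J(t)$ satisfies
the hypothesis of Lemma~\ref{L3}, and $|\delta J(t)|_*\to0$ uniformly in $t\le T$,
since $C^{1/2}(\GC)$ embeds compactly in $C(\GC)$. The positivity of $p^k$ and the
bound $|\tau^k|\le p^k$ give
\begin{equation}\label{mono}
|\delta J(s)|\le2\big(P^k(s)+P(s)\big)\le2\big(P^k(t)+P(t)\big)
\qquad\text{for }0\le s\le t .
\end{equation}

Subtracting from the integrated equation its limit, we obtain the decomposition
\begin{equation}\label{dec}
\delta u=z^k+y^k+b^k,\qquad z^k=A^{-1}\delta J,\quad
y^k(t)=-A^{-1}B\int_0^t\delta S\dd s,\quad b^k=A^{-1}(\delta u-\varrho\,\delta v).
\end{equation}
The operator $A^{-1}$ is compact from $L^2$ into $V$ and, by \eqref{reg}, into
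$C(\GC)$. So \eqref{unif} shows that $b^k\to0$ in both spaces, uniformly in
$t\le T$. With \eqref{dS}, this gives
\begin{equation}\label{dJ}
\|\delta J(t)\|_{V^*}^2=\|z^k(t)\|^2\le2\|\delta u(t)\|^2+KI_k(t)+o(1),
\end{equation}
again uniformly in $t\le T$.

Fix $t\le T$ and test \eqref{momk} by $\delta u$ on $(0,t)$. The inertial term equals
\[
\varrho\int_\Omega v^k(t)\cdot\delta u(t)\dd x
-\varrho\int_0^t\!\!\int_\Omega v^k\cdot\delta v\dd x\dd s
\]
and tends to zero. In the stress term we write $v^k=v+\delta v$ and
$S^k=S+\delta S$. The terms containing $v$, $S$ or $f$ tend to zero by weak
convergence. The term containing $\delta v$ equals
$\frac12\|\delta u(t)\|^2+o(1)$, and the one containing $\delta S$ is estimated by
\eqref{dS}. The pressure has a favourable sign, since
\[
p^k\delta u_\nr=p^k(u_\nr^k-h)+p^k(h-u_\nr)\ge0 .
\]
Hence
\begin{equation}\label{test1}
\frac12\|\delta u(t)\|^2\le\int_0^t\!\!\int_{\GC}\tau^k\cdot\delta u\dd a\dd s
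+KI_k(t)+o(1).
\end{equation}

We insert \eqref{dec} into the friction term. The contribution of $b^k$ tends to
zero by \eqref{mass}. For $y^k$, we integrate by parts in time:
\[
\int_0^t\!\!\int_{\GC}\tau^k\cdot y^k\dd a\dd s
=\langle Q^k(t),y^k(t)\rangle-\int_0^t\langle Q^k,\partial_ty^k\rangle\dd s .
\]
Here $Q^k$ can be replaced by $\delta Q$ at the cost of $o(1)$, because
$y^k(t)\wto0$ in $V$ and $\partial_ty^k\wto0$ in $L^2(0,t;V)$. Using \eqref{dS},
\eqref{PQ}, \eqref{dJ} and Young's inequality, we find
\begin{equation}\label{yk}
\int_0^t\!\!\int_{\GC}\tau^k\cdot y^k\dd a\dd s
\le\frac18\|\delta u(t)\|^2+KI_k(t)+o(1).
\end{equation}

The contribution of $z^k$ is the essential one. Fix $r\le R_0$. By Lemma~\ref{L3}
and \eqref{mono}, for all $s\le t$,
\[
|z^k(s,\cdot)|\le C\,G_r*\big(P^k(t)+P(t)\big)+o(1)\qquad\text{a.e.\ on }\GC,
\]
where $o(1)$ is uniform in $s$ and $x$. This majorant does not depend on $s$.
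Therefore the time integral falls on $p^k$ alone and produces $P^k(t)$ once more:
\begin{align*}
\int_0^t\!\!\int_{\GC}\tau^k\cdot z^k\dd a\dd s
&\le Cm\int G_r*\big(P^k(t)+P(t)\big)\dd P^k(t)+o(1)\\
&\le Cm\big(|\delta P(t)|_r^2+|P(t)|_r^2\big)+o(1).
\end{align*}
By \eqref{rnorm}, \eqref{PQ} and \eqref{dJ}, we conclude that
\begin{equation}\label{zk}
\int_0^t\!\!\int_{\GC}\tau^k\cdot z^k\dd a\dd s
\le C_1m\big(\|\delta u(t)\|^2+|P(t)|_r^2\big)+KI_k(t)+o(1),
\end{equation}
with $C_1$ and $K$ independent of $r$.

Assume $C_1m\le1/8$, and put $D(t)=\limsup_k\|\delta u(t)\|^2$, a bounded
measurable function on $[0,T]$. We combine \eqref{test1}, \eqref{yk} and
\eqref{zk}, let $k\to\infty$ using Fatou's lemma, and then let $r\to0$ using
\eqref{rnorm}. The result is $\frac14D(t)\le K\int_0^tD\dd s$. Thus $D=0$, and by
\eqref{dS}
\begin{equation}\label{strongu}
u^k\to u\ \text{ in }L^2(0,T;V),\qquad S^k\to S\ \text{ in }L^2((0,T)\times\Omega)
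\qquad\text{for every }T .
\end{equation}

\medskip\noindent{\it Step 4: Signorini's condition and the sign of the normal velocity.}
Let $\zeta\in C_{\rm c}^\infty(\R)$ be nonnegative and let $s\ge0$. The function
$\varphi=\zeta\,(u_\nr(\cdot+s)-h)^+$ belongs to $X_{\rm c}$ and vanishes a.e.\ on
$(0,\infty)\times\GC$. By \eqref{pconv}, $\int\varphi\dd p=0$. Hence
\begin{equation}\label{shift}
u_\nr(\cdot+s)\le h\quad p\text{-a.e.,\quad for each }s\ge0 .
\end{equation}
Since $\delta v\to0$ in $L^2$, \eqref{strongu} implies $u^k\to u$ in $X_\loc$. So
\eqref{pX} and \eqref{pconv} give
\[
\int\zeta(u_\nr-h)\dd p=\lim_{k\to\infty}\iint\zeta p^k(u^k_\nr-h)\ge0 .
\]
Together with \eqref{shift} for $s=0$, this proves $u_\nr=h$ $p$-a.e., and
\eqref{w3} follows.

We now differentiate the complementarity condition, a device familiar from
frictionless contact \cite{Ste}. By \eqref{shift} and \eqref{w3},
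$(u_\nr(\cdot+s)-u_\nr)/s\le0$ $p$-a.e. These quotients are averages of translates
of $v_\nr$, so they converge to $v_\nr$ in $X_\loc$ as $s\to0$. Therefore
\begin{equation}\label{vn}
v_\nr\le0\qquad p\text{-a.e.}
\end{equation}

\medskip\noindent{\it Step 5: Comparison of the energy balances and Coulomb's law.}
Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $(-\infty,T]$ and $\eta=0$
on $[T+1,\infty)$. Put
\[
W(v,S)=\frac\varrho2\|v_0\|_2^2+\int_0^\infty\varrho\eta\eta'\|v\|_2^2
+\eta^2\langle f-BS,v\rangle\dd t .
\]
By \eqref{strongu} and the strong convergence of $v^k$ in $L^2$, we have
$W(v^k,S^k)\to W(v,S)$.

Test \eqref{momk} by $\eta^2v^k$. The penalty energy vanishes at $t=0$ and
$\eta'\le0$, so $\iint\eta^2p^kv^k_\nr\ge0$. With \eqref{q} and \eqref{mass}, we
obtain
\begin{equation}\label{Ek}
\int_0^\infty\!\!\!\int_\Omega\eta^2\bbD e(v^k):e(v^k)\dd x\dd t
\le W(v^k,S^k)-\iint\eta^2\mu p^k|v^k_\tn|+o(1).
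\end{equation}
The function $\eta^2v$ is admissible in \eqref{Xlim}. The negative times
contribute $\int_{-\infty}^0\langle F,\bar v\rangle\dd t=-\frac\varrho2\|v_0\|_2^2$.
Thus \eqref{skew} gives the equality
\begin{equation}\label{Elim}
\int_0^\infty\!\!\!\int_\Omega\eta^2\bbD e(v):e(v)\dd x\dd t
=W(v,S)+\int\eta^2v_\tn\cdot{\rm d}\tau-\int\eta^2v_\nr\dd p .
\end{equation}
Define
\[
Y=\limsup_{k\to\infty}\int_\R\eta^2\|\delta v\|^2\dd t,\qquad
Z=\int\eta^2\big(\mu|v_\tn|\dd p+v_\tn\cdot{\rm d}\tau\big)
+\int\eta^2(-v_\nr)\dd p .
\]
Both integrals in $Z$ are taken with respect to nonnegative measures, by
$|\tau|\le\mu p$ and \eqref{vn}. We subtract \eqref{Elim} from \eqref{Ek} and apply
\eqref{pconv} to the fixed function $\eta^2\mu|v_\tn|$. This gives
\begin{equation}\label{YZ}
Y+Z\le\limsup_{k\to\infty}\Big(-\iint\eta p^k\varphi^k\Big),\qquad\text{where}\quad
\varphi^k=\mu\big(|\eta v^k_\tn|-|\eta v_\tn|\big).
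\end{equation}

It remains to bound the right-hand side by a small multiple of $Y$. In
$H^{-1}(\Omega)$ we have
\[
\varrho\,\partial_t(\eta\,\delta v)=\eta\dv(\bbD e(\delta v)+\delta S)
+\varrho\eta'\delta v,
\]
with all terms vanishing for $t<0$. Lemma~\ref{L1} and \eqref{strongu} yield
\begin{equation}\label{half}
\limsup_{k\to\infty}\varrho\,[\eta\,\delta v]^2\le CY .
\end{equation}
Apply Lemma~\ref{L2} to $z_k=\eta v^k_\tn$. It shows that $\varphi^k\wto0$ in $X$
and
\begin{equation}\label{phik}
[\varphi^kn]\le m[\eta\,\delta v]+o(1),\qquad
\|\varphi^kn\|_{L^2(\R;V)}\le Cm\|\eta\,\delta v\|_{L^2(\R;V)}+o(1).
\end{equation}
The derivatives of $\mu$ and $n$ do not affect these constants, because they
multiply functions that tend to zero in $L^2$.

Now test the difference of \eqref{Xk} and \eqref{Xlim} by $\eta\varphi^kn$. The
friction tractions drop out. Also $\int\eta\varphi^k\dd p\to0$, since $p$ has finite
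energy and $\varphi^k\wto0$. Hence
\begin{align*}
-\iint\eta p^k\varphi^k
&=\varrho\langle\!\langle\partial_t\delta v,\eta\varphi^kn\rangle\!\rangle
+\int_0^\infty\!\!\!\int_\Omega\eta\big(\bbD e(\delta v)+\delta S\big):e(\varphi^kn)
\dd x\dd t+o(1)\\
&\le\varrho\,[\eta\,\delta v][\varphi^kn]
+\|\eta\,\delta v\|_{L^2(\R;V)}\|\varphi^kn\|_{L^2(\R;V)}+o(1).
\end{align*}
By \eqref{YZ}--\eqref{phik}, we arrive at
\[
Y+Z\le C_2mY .
\]
We choose
\[
\mu_*=\min\Big(1,\frac1{8C_1},\frac1{2C_2}\Big).
\]
For $m\le\mu_*$ it follows that $Y=Z=0$. Since $T$ is arbitrary, $Z=0$ means that
$v_\nr=0$ $p$-a.e.\ and that \eqref{w4} holds. By \eqref{half}, $Y=0$ gives
\begin{equation}\label{strongv}
v^k\to v\qquad\text{strongly in }X_\loc .
\end{equation}

\medskip\noindent{\it Step 6: The heat equation and the energy balances.}
By \eqref{strongu}, \eqref{strongv} and the bounded a.e.\ convergence of $g^k$, we
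have $\xi^k\to\xi$ in $L^1((0,T)\times\Omega)$. Lemma~\ref{L2} gives
$|v_\tn^k|\to|v_\tn|$ in $X_\loc$. Therefore \eqref{q}, \eqref{mass}, \eqref{pX} and
\eqref{pconv} imply
\[
\iint q^k\varphi\to\int\varphi\,\mu|v_\tn|\dd p\qquad
\text{for all }\varphi\in C_{\rm c}^\infty(\R\times\overline\Omega).
\]
The other terms of the heat equation are linear, and \eqref{w2} follows.

Finally, test \eqref{Xlim} by $\zeta v$ with $\zeta\in C_{\rm c}^\infty(\R)$. We use
\eqref{skew}, \eqref{w4}, the identity $v_\nr=0$ $p$-a.e., and the relation
$S:e(v)=\frac12\partial_t(\bbC^{-1}S:S)+g(w)|\dev S|^2$, which follows from
\eqref{creep}. We obtain
\[
-\int_0^\infty\zeta'E\dd t+\int_0^\infty\!\!\!\int_\Omega\zeta\xi\dd x\dd t
+\int\zeta\mu|v_\tn|\dd p=\zeta(0)E(0)+\int_0^\infty\zeta\langle f,v\rangle\dd t .
\]
This is \eqref{en1} for a.a.\ $t$. Adding \eqref{w2} with $\varphi=\zeta(t)$ gives
\eqref{en2}.\hfill$\Box$

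\section{Concluding remarks}\label{s6}

We end with some comments on what Theorem~\ref{main} covers and what it leaves
open.

\begin{remark}[{\sl The threshold}]
Smallness of $\mu$ enters twice: in Step 3 to exclude frictional asperities, and in
Step 5 to exclude a defect in the slip velocity. We have not computed $\mu_*$.
Existence for arbitrary friction coefficients is not proved here, and neither is
uniqueness. For purely elastic solids, sliding with a large coefficient can be
ill-posed \cite{Ren}.
\end{remark}

\begin{remark}[{\sl Small viscosity}]
The threshold does not depend on $\varrho$, $\bbC$, the loads or the thermal data.
Dividing the momentum and heat equations by $\varepsilon>0$ shows that the same
$\mu_*$ works for the viscosity $\varepsilon\bbD$. The viscosity can thus be
arbitrarily small. The estimates do not survive the limit $\varepsilon\to0$, so the
purely elastic problem is not covered.
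\end{remark}

\begin{remark}[{\sl Impacts}]
The identity $v_\nr=0$ $p$-a.e.\ says that the pressure does no work, also during
impacts. All losses of mechanical energy are due to viscosity, creep and sliding,
and all of them reappear as heat. For the energy balance in frictionless
viscoelastic contact, see \cite{PS,Ste}.
\end{remark}

\begin{remark}[{\sl The contact zone}]
The friction coefficient need not vanish near the edge of $\GC$, and $\GC$ can be
any compact subset of a $C^{1,1}$ part of the boundary away from $\GD$. The choice
$\GC=\Gamma$, $\GD=\emptyset$ is allowed for a $C^{1,1}$ domain. It describes a free
body moving in a rigid cavity, within the small-displacement theory.
\end{remark}

\begin{remark}[{\sl Further thermal couplings}]
As in \cite{Rou}, the enthalpy acts on the Maxwell element while the Stokes dashpot
stays fixed. Step 3 relies on this, because it integrates $\bbD e(v)$ in time and
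applies \eqref{reg}. A dependence of $\bbD$ or $\mu$ on the temperature would need
more regularity of $\theta$ than the $L^1$-theory provides, and is left open.
\end{remark}

\end{document}
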